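\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Nm}{\mathrm N}

\begin{document}

\title[Strong approximation for elementary factorizations]{Strong approximation for elementary factorizations in $\SL_2$ over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

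\begin{abstract}
Let $k$ be a global field and $S$ a set of at least two places of $k$. We prove that the factorizations of a matrix in $\SL_2(k)$ into $N\ge5$ elementary matrices satisfy strong approximation away from $S$, apart from one degenerate case with $N=5$. The only obstruction is the power reciprocity law, and it occurs only if all places in $S$ are complex. The bounds $N\geq5$ and $|S|\ge2$ are both optimal. As a consequence, we find the exact elementary width at every congruence level over every ring of $S$-integers with infinitely many units, in any characteristic. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a global field. We write
$$
L(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad U(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}
$$
for the \emph{elementary} matrices. Given $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(k)$ and $N\ge1$, the equation
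\begin{equation}\label{E:main}
L(x_1)\,U(x_2)\,L(x_3)\,U(x_4)\cdots=A\qquad(N\text{ factors})
\end{equation}
defines an affine $k$-variety $V_N(A)$.

Morgan, Rapinchuk and Sury \cite{MRS} proved that if $\cO$ is a ring of $S$-integers in a number field and $\cO^\times$ is infinite, then $V_9(A)$ has an $\cO$-point for every $A\in\SL_2(\cO)$. Our aim is to replace this existence statement by a local-global principle, valid from $N=5$ on: we determine exactly which local solutions of (\ref{E:main}) are limits of global ones.

There is one necessary condition. Let $\mu(k)$ be the group of roots of unity in $k$. Multiplying out a solution $x_v\in V_N(A)(k_v)$ in the metaplectic cover of $\SL_2(k_v)$ produces an element $\eps_v(x_v)\in\mu(k)$, given by an explicit product of Hilbert symbols (see \S2). For a global solution, the product of these elements over all places is $1$. For a finite set $S$ of places, let $\mathbb A^S$ be the ring of adeles without the components in $S$.

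\begin{thm}\label{T:Main}
Let $k$ be a global field and $S$ a finite set of places of $k$ with $|S|\ge2$. Let $A\in\SL_2(k)$ and $N\ge5$; if $N=5$, assume that $b\ne0$. Put $V=V_N(A)$.

{\rm(a)} If some place in $S$ is not complex, then $V(k)$ is dense in $V(\mathbb A^S)$.

{\rm(b)} If all places in $S$ are complex, then the closure of $V(k)$ in $V(\mathbb A^S)$ consists of the points $(x_v)$ with $\prod_{v\notin S}\eps_v(x_v)=1$.
\end{thm}

Thus the entries of an integral factorization can be prescribed modulo any nonzero ideal, subject only to local solubility and, in case (b), to reciprocity. Moreover, $S$ need not contain the archimedean places, so the entries can be prescribed approximately at those places too. For example, a matrix in $\SL_2(\Z[1/6])$ with $b,c>0$ and $a,d>1$ is a product of five elementary matrices whose parameters are \emph{positive} elements of $\Z[1/6]$.

Earlier work concerns mainly the existence of integral points. Assuming a generalized Riemann hypothesis, the method of Cooke and Weinberger \cite{CW} gives $5$, $6$ or $7$ factors, depending on $k$ and $S$ (see \cite{JZ1}). The first unconditional bound for general number rings, which is not explicit, is due to Carter, Keller and Paige (see \cite{Mo}). Vsemirnov \cite{Vs} obtained $5$ factors for $\Z[1/p]$, and Queen \cite{Qu} obtained $5$ for certain rings in function fields. Jordan and Zaytman \cite{JZ1} lowered the bound $9$ of \cite{MRS} to $8$ when $S$ contains a real or a finite place. Bounds of $7$ for number fields and $8$ for function fields, due to Kunyavski\u\i, Morris and Rapinchuk, are reported in \cite{KPV}. The varieties $V_N(A)$ were studied in \cite{JZ2}, where it is shown that for number rings with infinitely many units and $N\ge4$ the integral points are Zariski-dense once they exist.

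Theorem \ref{T:Main} settles the question of length at all congruence levels at once. Let $S$ contain the archimedean places, let $\cO$ be the ring of $S$-integers, and let $\fq$ be a nonzero ideal of $\cO$. Denote by $E(\fq)$ the group generated by $U(\cO)$ and $L(\fq)$. It has finite index in $\SL_2(\cO)$ when $\cO^\times$ is infinite \cite{Va}. Its \emph{width} is the least $N$ such that each of its elements is a product of $N$ elements of $U(\cO)\cup L(\fq)$. Put $\mu=|\mu(k)|$.

\begin{cor}\label{C:width}
Assume that $\cO^\times$ is infinite. If $\cO$ is the ring of integers of a totally imaginary number field and $\fq$ is not divisible by $\mu\prod_{p\mid\mu}(1-\zeta_p)$, then the width of $E(\fq)$ is $6$. In all other cases, including every case in positive characteristic, it is $5$.
\end{cor}

None of the assumptions of Theorem \ref{T:Main} can be dropped. Its conclusion fails in general for $N=4$ and for $N=5$, $b=0$, and it always fails if $|S|\le1$ (Proposition \ref{P:sharp}).

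The proof reduces to finding $\alpha,\xi\in k^\times$ with prescribed local behaviour such that $\alpha\equiv1\pmod\xi$ and $\xi\equiv1\pmod\alpha$. A direct approach would need a form of Artin's primitive root conjecture for the unit group. Over number fields we avoid this as follows. We fix in advance many primes that are allowed to divide $\alpha$, with arbitrary exponents. They generate a group of large rank, for which the sieve method of Gupta and Murty \cite{GM} (see also \cite{HB}, \cite{HM}) provides a suitable prime divisor of $\xi$. The exponents that result are uncontrolled. This does no harm, because the closure of an infinite group of units is open at a prime of degree one, a fact that is also central in \cite{MRS}.

The paper is arranged as follows. In \S2 we describe the varieties $V_N(A)$ and the invariants $\eps_v$. The arithmetic is contained in \S3, whose main result is Theorem \ref{T:Key}. In \S4 we prove Theorem \ref{T:Main} and the upper bounds in Corollary \ref{C:width}. The examples of \S5 give the lower bounds and show that the hypotheses are needed.

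\vskip2mm
\noindent{\bf Notations and conventions.} We write $k_v$ for the completion of $k$ at $v$ and, for finite $v$, $\cO_v$ for its valuation ring. Primes are identified with finite places, and $\Nm\fp$ is the order of the residue field. A prime $\fp$ of a number field has \emph{degree one} if $k_\fp=\Q_p$. We let $\zeta_n$ be a primitive $n$-th root of unity, and $(\ ,\ )_v$ the Hilbert symbol of order $\mu$. The Artin map from the ideles to $\Gal(k^{\rm ab}/k)$ is denoted by $\Art$; it sends uniformizers to Frobenius elements. For an abelian group $W$, we write $W^n$ for its subgroup of $n$-th powers.

\section{The factorization varieties}

\noindent{\bf 1. Equations.} Define the continuants $Q_j=Q_j(x_2,\dots,x_{j+1})$ by
$$
Q_{-1}=0,\qquad Q_0=1,\qquad Q_j=x_{j+1}Q_{j-1}+Q_{j-2}.
$$
The product of the first $i$ factors in (\ref{E:main}) has first row $(Q_{i-1},Q_{i-2})$ for odd $i$, and $(Q_{i-2},Q_{i-1})$ for even $i$. Two unimodular matrices with the same first row differ by a left factor $L(x)$. Hence, as in \cite{JZ2}, we may eliminate $x_1$ and define $V_N(A)$ by
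$$
Q_{N-2}=\kappa,\qquad Q_{N-1}=\kappa',
$$
where $(\kappa,\kappa')=(b,a)$ for odd $N$ and $(\kappa,\kappa')=(a,b)$ for even $N$. Let $Y_n(\kappa)$ be the hypersurface $Q_n=\kappa$ in affine $n$-space. Solving for $x_N$ if $\kappa\neq0$, and for $x_{N-1}$ if $\kappa=0$, we obtain
\begin{equation}\label{E:iso}
V_N(A)\simeq Y_{N-2}(\kappa)\ \text{ if }\kappa\ne0,\qquad
V_N(A)\simeq Y_{N-3}(\kappa')\times\mathbb G_a\ \text{ if }\kappa=0 .
\end{equation}

\begin{lem}\label{L:geom}
Let $N$ and $A$ be as in Theorem \ref{T:Main}. Then $V=V_N(A)$ is geometrically integral, and $Q_1Q_2Q_3$ does not vanish identically on $V$. For every place $v$, the $k_v$-points of any nonempty Zariski-open subset of $V$ are dense in $V(k_v)$.
\end{lem}

\begin{proof}
The hypersurface occurring in (\ref{E:iso}) is $Y_n(\lambda)$ with $n\ge3$ and $\lambda\ne0$. Consecutive continuants are coprime, so $Q_{n-1}=x_nQ_{n-2}+Q_{n-3}$ is absolutely irreducible. It does not divide the nonzero polynomial $Q_{n-2}-\lambda$, which does not involve $x_n$. Therefore $Q_n-\lambda=x_{n+1}Q_{n-1}+(Q_{n-2}-\lambda)$ is absolutely irreducible, and $x_2,\dots,x_n$ are algebraically independent on $Y_n(\lambda)$. This gives the first two claims; note that $Q_3=\lambda$ if $n=3$.

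The maps $(x,y,z)\mapsto U(x)L(y)U(z)$ and $(x,y,z)\mapsto L(x)U(y)L(z)$ are open immersions on $y\ne0$. So $V$ is smooth at each point where one of $x_2,\dots,x_{N-1}$ is nonzero. Any other point is the limit, as $t\to0$, of the smooth points obtained by setting $x_2=t$ and $x_4=-t$. The last claim now follows from the implicit function theorem.
\end{proof}

For $N=5$ and $b\ne0$, the open subset $Q_1Q_2\ne0$ of $V_5(A)$ is a torus with coordinates $\alpha=Q_2$ and $\xi=Q_1/b$. Explicitly,
\begin{equation}\label{E:chart}
x_2=b\xi,\qquad x_3=\frac{\alpha-1}{b\xi},\qquad x_4=\frac{b(1-\xi)}{\alpha},\qquad x_5=\frac{a-\alpha}{b}.
\end{equation}

We also record the situation over a local ring $\Lambda$ with an ideal $\fq$, possibly $\fq=\Lambda$. Let $\Gamma_1(\fq)$ be the group of matrices in $\SL_2(\Lambda)$ with $c\equiv0$ and $a\equiv d\equiv1\pmod\fq$. One of $b$, $b+a$ is a unit $b'$, and the column operations $(a,b)\to(a,b')\to(1,b')\to(1,0)$ show that
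\begin{equation}\label{E:local}
\Gamma_1(\fq)=L(\fq)\,U(\Lambda)\,L(\fq)\,U(\Lambda).
\end{equation}
In particular, for $N\ge4$ the variety $V_N(A)$ has $k$-points, and it has $\cO_v$-points whenever $A\in\SL_2(\cO_v)$.

\vskip2mm
\noindent{\bf 2. The reciprocity invariant.} This is needed only when $k$ is a number field. For $P\in\SL_2(k_v)$ with first row $(a,b)$, put $t(P)=b$ if $b\ne0$, and $t(P)=a$ otherwise. By Kubota \cite{Ku1}, \cite{Ku2}, after conjugation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, the function
$$
\sigma_v(P,P')=\left(\frac{t(PP')}{t(P)},\frac{t(PP')}{t(P')}\right)_v
$$
is a cocycle defining a topological central extension $\widetilde G_v=\SL_2(k_v)\times\mu(k)$ of $\SL_2(k_v)$. If $v$ is finite, the part of this extension of order prime to the residue characteristic splits over $\SL_2(\cO_v)$. The relations $(y,1-y)_v=(y,-y)_v=1$ give
\begin{equation}\label{E:cocycle}
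\sigma_v(P,L(x))=1,\qquad \sigma_v(P,U(x))=\left(\frac{t(PU(x))}{t(P)},\,a\right)_v\quad\text{if }a\ne0 .
\end{equation}
Hence $x\mapsto(L(x),1)$ and $x\mapsto(U(x),1)$ are homomorphisms. They are continuous, because $(U(x),1)$ is the $\mu$-th power of any lift of $U(x/\mu)$, and likewise for $L$.

For any word $x$ in elementary matrices $g_1,\dots,g_N$ with product $A$, we define $\eps_v(x)$ by $(g_1,1)\cdots(g_N,1)=(A,\eps_v(x))$. That is,
\begin{equation}\label{E:eps}
\eps_v(x)=\prod_{i=2}^N\sigma_v(g_1\cdots g_{i-1},\,g_i).
\end{equation}

\begin{lem}\label{L:eps}
{\rm(a)} The function $\eps_v$ is locally constant on $V_N(A)(k_v)$, and trivial if $v$ is complex.

{\rm(b)} If $v$ is finite and $v\nmid\mu$, then all words over $\cO_v$ with the same product have the same $\eps_v$.

{\rm(c)} For a word $x$ over $k$, almost all $\eps_v(x)$ equal $1$, and $\prod_v\eps_v(x)=1$.

{\rm(d)} In the coordinates {\rm(\ref{E:chart})}, $\eps_v(x)=(\alpha,\xi)_v$.
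\end{lem}

\begin{proof}
Part (a) follows from the continuity of the lifts. In (b), a splitting over $\SL_2(\cO_v)$ agrees with our lifts on $U(\cO_v)$ and $L(\cO_v)$, since $\cO_v$ is $\mu$-divisible. Part (c) is Hilbert reciprocity applied to (\ref{E:eps}). In (d), formula (\ref{E:cocycle}) shows that only $i=4$ contributes, and its contribution is $(b/x_2,\alpha)_v=(\alpha,\xi)_v$.
\end{proof}

Thus $\prod_{v\notin S}\eps_v$ is a well-defined, locally constant function on $V_N(A)(\mathbb A^S)$ for $N\geq4$. It is trivial on $V_N(A)(k)$ if all places in $S$ are complex.

\section{Results from Algebraic Number Theory}

In this section $S$ and $T$ are disjoint finite sets of places, $|S|\ge2$, and $S\cup T$ contains the archimedean places. We let $R$ be the ring of $(S\cup T)$-integers. For each $v\in S\cup T$ we fix an open subgroup $\Omega_v\subset k_v^{\times\mu}$ as follows. For archimedean $v$ it is the identity component of $k_v^\times$. If $k$ is a function field and $v\in S$, it is $k_v^{\times\mu}$. In all other cases it is a subgroup of $\cO_v^\times$, which may be taken as small as we like.

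\vskip2mm
\noindent{\bf 1. Prime elements.} Let $\Sigma$ be a finite set of primes of $R$, and $Z$ an open subgroup of $\prod_{\fp\in\Sigma}\cO_\fp^\times$. Set
$$
\mathcal U=\prod_{v\in S\cup T}\Omega_v\times Z\times\prod_{v\notin S\cup T\cup\Sigma}\cO_v^\times .
$$
Then $k^\times\mathcal U$ is open of finite index in the idele group. Let $k_Z$ be its class field.

\begin{lem}\label{L:gen}
Let $\mathbf y=(y_v)$ be an idele with $y_v=1$ outside $S\cup T$. Let $\fc\notin\Sigma$ be a prime of $R$ whose Frobenius element in $k_Z$ is $\Art(\mathbf y)^{-1}$. Then $\fc=\gamma R$, where $\gamma\in y_v\Omega_v$ for all $v\in S\cup T$ and $\gamma\in Z$.
\end{lem}

\begin{proof}
The product of $\mathbf y$ and a uniformizer at $\fc$ lies in $\gamma\,\mathcal U$ for some $\gamma\in k^\times$.
\end{proof}

By Chebotarev's theorem there are infinitely many such $\fc$, and in a number field they can be taken of degree one.

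\begin{lem}\label{L:Kummer}
Let $\mathbf y$ be as above and $\tau=\Art(\mathbf y)^{-1}$. Let $m$ be a multiple of $\mu$, prime to the characteristic, with $\tau(\zeta_m)=\zeta_m$. Suppose that $\alpha_0\in k^\times$ has valuation $1$ at a prime unramified in $k(\zeta_m)$, and that $\prod_{v\in S\cup T}(\alpha_0,y_v)_v=1$. Then $\tau$ extends to an automorphism of $Kk^{\rm ab}$ that is trivial on $K=k(\zeta_m,\sqrt[m]{\alpha_0})$.
\end{lem}

\begin{proof}
By Eisenstein's criterion, $\Gal(K/k(\zeta_m))\simeq\langle\zeta_m\rangle$, and $\Gal(K/k)$ acts on this group in the natural way. The invariants of this action have order $\mu$. As the group is cyclic, so do the coinvariants. Hence $K\cap k^{\rm ab}=k(\zeta_m,\sqrt[\mu]{\alpha_0})$. The hypotheses say that $\tau$ is trivial on this field.
\end{proof}

\noindent{\bf 2. Units and density.} Let $k$ be a number field of degree $\nu$. Let $T_\infty$ be the set of archimedean places in $T$, and put
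$$
D=\prod_{v\in T_\infty}\Omega_v,\qquad W_1=\{u\in R^\times: u\in\Omega_v\text{ for all }v\in T\}.
$$
The group $D$ is a connected abelian Lie group, and $W_1$ has finite index in the group of $(S\cup T_\infty)$-units. By Dirichlet's theorem, $W_1$ has rank $|S|+|T_\infty|-1$, and its image in $D$ has cocompact closure.

\begin{lem}\label{L:units}
There is an infinite subgroup $W\subset W_1$ with the following properties.

{\rm(a)} Every coset in $W$ of a subgroup of finite index contains elements arbitrarily close to $1$ in $D$.

{\rm(b)} If $\fp_1,\dots,\fp_r$ are primes of $R$ of degree one over distinct rational primes, then for each $n\ge1$ the closure of $W^n$ in $\prod\cO_{\fp_i}^\times$ is open.
\end{lem}

\begin{proof}
Let $H$ be the identity component of the closure of $W_1$ in $D$, and let $W$ be the preimage of $H$ in $W_1$. Then $W_1/W$ is a discrete subgroup of $D/H$, so its rank is at most $|T_\infty|$. Since $|S|\geq2$, the group $W$ is infinite. It is dense in $H$. As $H$ is connected, every subgroup of finite index in $W$ is also dense in $H$, and (a) follows.

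For (b), take $u\in W^n$ of infinite order. A power of $u$ lies in $\prod(1+2p_i\Z_{p_i})\simeq\prod\Z_{p_i}$ and has all components nontrivial. Since the $p_i$ are distinct, it generates topologically an open subgroup.
\end{proof}

A \emph{split family} is a system $g_1,\dots,g_r$ of totally positive algebraic integers of $k$, with $r\ge\nu^2-\nu+2$, such that $g_i$ generates a positive power of a prime $\fp_i\notin S\cup T$, and the $\fp_i$ lie over distinct rational primes that split completely in $k$. Split families of any large size exist, and they can be chosen to avoid any finite set of primes. Replacing the $g_i$ by positive powers gives another split family.

The next lemma uses the following theorem of Waldschmidt \cite[Theorem 1.16]{Wa}: a $\nu\times l$ matrix whose entries are $\Q$-linearly independent logarithms of algebraic numbers has rank at least $\nu l/(\nu+l)$. For this way of producing dense subgroups, compare \cite{Ro}. The lemma is vacuous if $T_\infty=\emptyset$.

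\begin{lem}\label{L:dense}
For a split family $g_1,\dots,g_r$ and any $n\ge1$, the semigroup generated by $W_1^n$ and $g_1^n,\dots,g_r^n$ is dense in $D$.
\end{lem}

\begin{proof}
A closed subsemigroup of a compact group is a group, and the closure of $W_1^n$ is cocompact in $D$. So it is enough to show that any split family generates a dense subgroup of the identity component of $(k\otimes\mathbb R)^\times$.

Suppose it does not. Write $g_i=\exp\lambda_i$ with $\lambda_i\in k\otimes\mathbb R$. There is then a nonzero real linear form $f$ with $f(\lambda_i)\in\Z$ for all $i$. Hence $f$ vanishes on $r-1$ independent integral combinations of the $\lambda_i$. The images of these combinations under the $\nu$ embeddings $\iota\colon k\to\mathbb C$ form a $\nu\times(r-1)$ matrix of rank less than $\nu$.

The $\nu r$ numbers $\iota(g_i)$ are pairwise coprime nonunits, because the rational primes under the $\fp_i$ are distinct and split completely. So the entries of our matrix are $\Q$-linearly independent logarithms of algebraic numbers. Since $r-1>\nu(\nu-1)$, Waldschmidt's bound exceeds $\nu-1$, a contradiction.
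\end{proof}

\noindent{\bf 3. Primes with large subgroups of residues.} The first statement is of Gupta--Murty type. It is essential for us that $r_0$ does not depend on $F$.

\begin{prop}\label{P:sieve}
For every number field $K$ there is an integer $r_0$ with the following property. Let $\tau\in\Gal(K^{\rm ab}/K)$ fix exactly $m<\infty$ roots of unity, let $F/K$ be a finite abelian extension, and let $B\ge1$ be an integer. Let $g_1,\dots,g_r$, $r\ge r_0$, be multiplicatively independent algebraic integers of $K$. Then there are infinitely many primes $\fP$ of $K$ of degree one, with Frobenius element $\tau|F$, such that

{\rm(1)} $\Nm\fP-1=mm'$, where $m'$ is an integer prime to $B$;

{\rm(2)} $g_1^m,\dots,g_r^m$ generate the group of nonzero $m$-th powers modulo $\fP$.
\end{prop}

\begin{proof}
Replace $B$ by a multiple that is divisible by $2m$ and by the discriminant of $F$. Then adjoin to $F$ the roots $\zeta_{m\ell}$ for all primes $\ell\mid B$. The new field $F$ is unramified over $\Q$ outside $B$. Since $\tau$ fixes $\zeta_m$ and moves each $\zeta_{m\ell}$, condition (1) holds for all unramified $\fP$ with Frobenius element $\tau|F$.

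Let $\pi_\tau(X;e)$ be the number of such $\fP$ with $\Nm\fP\le X$ and $\Nm\fP\equiv1\pmod e$. We use the Bombieri--Vinogradov theorem of Murty and Petersen \cite{MP}, in the case of an abelian extension. It provides $\delta\in(0,1)$, depending only on $[K:\Q]$, such that for every $C>0$
$$
\sum_{e\le X^{3\delta},\ (e,B)=1}\left|\pi_\tau(X;e)-\frac{\mathrm{li}\,X}{[F:K]\,\varphi(e)}\right|\ll\frac{X}{(\log X)^C}.
$$
The implied constant may depend on $F$. Apply the lower bound linear sieve \cite[Ch.~12]{FI} to the numbers $\Nm\fP-1$, with level $X^{3\delta}$, sifting by the primes $\ell<X^\delta$ not dividing $B$. We get $\gg X/(\log X)^2$ primes $\fP$ of norm at most $X$ for which $m'$ has no prime factor below $X^\delta$. Only $O(X^{1/2})$ of them fail to have degree one.

Take $r_0\ge1/\delta$. Suppose that (2) fails for one of these $\fP$, not dividing any $g_i$. Then the $g_i^m$ generate a proper subgroup of a group of order $m'$, so this subgroup has order at most $Y=X^{1-\delta}$. By the pigeonhole principle, $\prod g_i^{me_i}\equiv1\pmod\fP$ for some integers $e_i$ with $0<\max|e_i|\le Y^{1/r}$. There are $O(Y)$ such vectors $(e_i)$. Each gives a nonzero number $\prod g_i^{me_i}-1$ of logarithmic height $O(Y^{1/r})$, hence $O(Y^{1/r})$ primes $\fP$. So (2) fails for only $O(Y^{1+1/r})=O(X^{1-\delta^2})$ primes.
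\end{proof}

In a function field a single generator suffices. This goes back to Bilharz \cite{Bi}; see also \cite{Qu} and \cite{Le}. We include the short proof.

\begin{prop}\label{P:ff}
Let $k$ be a function field with constant field $\F_q$, let $F/k$ be a finite Galois extension, and let $\tau\in\Gal(F/k)$. Let $u\in k^\times$ and $M\ge1$ be such that $u$ is not an $\ell$-th power in $F\overline\F_q$ for any prime $\ell\nmid qM$. Then there are infinitely many primes $\fc$ of $k$ with Frobenius element conjugate to $\tau$ for which every prime factor of the index of $\langle u\rangle$ in $(\cO_\fc/\fc)^\times$ divides $M$.
\end{prop}

\begin{proof}
Let $n$ be a large integer such that $\tau$ acts on the constant field of $F$ by $y\mapsto y^{q^n}$. Extend $\tau$ to $F\overline\F_q$ by the same formula on $\overline\F_q$. The fixed field of this extension contains $k$. It is the function field of a smooth projective curve $C$ over $\F_{q^n}$ that becomes isomorphic over $\overline\F_q$ to the curve of $F$. All but $O(q^{n/2})$ of the points of $C(\F_{q^n})$ lie over unramified primes of $k$ of degree $n$, and these primes have Frobenius element conjugate to $\tau$.

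Let $m'$ be the largest divisor of $q^n-1$ prime to $M$. By Weil's bounds, $|C(\F_{q^n})|=q^n+O(q^{n/2})$, and $\sum_P\chi(u(P))=O(q^{n/2})$ for each nontrivial character $\chi$ of $\F_{q^n}^\times$ of order dividing $m'$. The constants do not depend on $n$ or $\chi$. By inclusion--exclusion, the number of points $P$ at which $u(P)$ is not an $\ell$-th power for any prime $\ell\mid m'$ is
$$
q^n\varphi(m')/m'+O\big(2^{\omega(m')}q^{n/2}\big),
$$
where $\omega$ counts prime factors. The main term is $\gg q^n/n$, and the error is $O(q^{2n/3})$.
\end{proof}

\noindent{\bf 4. Key statement.}

\begin{thm}\label{T:Key}
Let $\alpha_v,\xi_v\in k_v^\times$ be given for $v\in T$. If all places in $S$ are complex, assume that $\prod_{v\in T}(\alpha_v,\xi_v)_v=1$. Then there exist nonzero $\alpha,\xi\in R$, arbitrarily close to $\alpha_v,\xi_v$ for all $v\in T$, such that
$$
\alpha\equiv1\pmod{\xi R}\qquad\text{and}\qquad\xi\equiv1\pmod{\alpha R}.
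$$
\end{thm}

\begin{proof}
At a place that is not complex, the Hilbert symbol takes all values in $\mu(k)$. So in every case we can choose $\alpha_v,\xi_v\in k_v^\times$ for $v\in S$ with
\begin{equation}\label{E:recip}
\prod_{v\in S\cup T}(\alpha_v,\xi_v)_v=1 .
\end{equation}
Let $\mathbf y$ be the idele with components $\xi_v$ on $S\cup T$ and $1$ elsewhere, and put $\tau=\Art(\mathbf y)^{-1}$. Multiplying the $\xi_v$ by $\mu$-th powers preserves (\ref{E:recip}). We first treat number fields, in five steps.

\vskip1mm
\emph{Step 1: we may assume that $\tau$ fixes only finitely many roots of unity.} Add to $T$ a finite place $v_0$ whose residue characteristic differs from those of all finite places in $S\cup T$. Set $\alpha_{v_0}=1$, and let $\xi_{v_0}$ be a uniformizer. This preserves (\ref{E:recip}), and a solution of the new problem that is close enough at $v_0$ solves the old one.

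Let $\ell$ be a rational prime not lying under $S\cup T$. Then $\tau$ raises the roots of unity of $\ell$-power order to the power
$$
\rho=\pm\prod_{v\in S\cup T,\ v\text{ finite}}(\Nm v)^{-v(\xi_v)},
$$
with a sign independent of $\ell$. Because of $v_0$, we have $\rho\ne1$. So $\tau$ fixes finitely many of these roots for each such $\ell$, and only the root $1$ for almost all $\ell$.

For each of the remaining primes $\ell$, pick $v\in S\cup T$ above $\ell$. Multiplying $\xi_v$ by a unit changes the action of $\tau$ only on the $\ell$-power roots of unity, and it does so through the norm of that unit. After an arbitrarily small change of this kind, that action is nontrivial. So $\tau$ now fixes a finite number $m$ of roots of unity, and $\mu\mid m$.

We now fix the groups $\Omega_v$, as small as the desired approximation requires, and take $W\subset W_1$ from Lemma \ref{L:units}. We must find $\alpha\in\alpha_v\Omega_v$ and $\xi\in\xi_v\Omega_v$ for $v\in T$, with $\alpha/\alpha_v$ and $\xi/\xi_v$ as close to $1$ in $D$ as we wish.

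\vskip1mm
\emph{Step 2: auxiliary primes for $\xi$.} Choose a split family $(\beta_j)$, supported at primes $\fb_j$, with $\beta_j\in\Omega_v$ for all $v\in T$. Let $B$ be the product of the residue characteristics of the $\fb_j$. By Lemma \ref{L:units}(b), for some $s\ge1$ the group
$$
Z=\prod_j\big(1+\fb_j^s\cO_{\fb_j}\big)
$$
lies in the closure of $W^m$.

\vskip1mm
\emph{Step 3: the primes dividing $\alpha$.} By Lemma \ref{L:gen} there is a prime $\fp_0=\alpha_0R$ of degree one, not dividing $mB$, with $\alpha_0\in\alpha_v\Omega_v$ for $v\in S\cup T$ and $\alpha_0\in Z$. Put $K=k(\zeta_m,\sqrt[m]{\alpha_0})$. By (\ref{E:recip}) and Lemma \ref{L:Kummer}, $\tau$ extends to an element of $\Gal(K^{\rm ab}/K)$, which we also denote by $\tau$. Let $r_0$ be the constant of Proposition \ref{P:sieve} for $K$.

Choose a split family $g_1,\dots,g_r$ with $r\ge r_0$, supported at primes $\fp_1,\dots,\fp_r$ whose residue characteristics are prime to $B\cdot\Nm\fp_0$. Passing to powers, we may assume that $g_i\in Z$ and $g_i\in\Omega_v$ for $v\in T$. By Lemma \ref{L:units}(b), the closure $Z'$ of $W$ in $\prod_{i=0}^r\cO_{\fp_i}^\times$ is open.

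\vskip1mm
\emph{Step 4: the remaining prime dividing $\xi$.} Apply Proposition \ref{P:sieve} with $F=Kk_{Z'}$. We obtain a prime $\fP$ of $K$ of degree one, lying over a prime $\fc$ of $R$ different from all $\fb_j$ and $\fp_i$. The Frobenius element of $\fc$ in $k_{Z'}$ is $\tau$. So Lemma \ref{L:gen} gives
$$
\fc=\gamma R,\qquad\gamma\in\xi_v\Omega_v\ \ (v\in T),\qquad\gamma\in Z'.
$$
Moreover $\Nm\fc-1=mm'$ with $m'$ prime to $B$. The element $\alpha_0$ is an $m$-th power in $K$, and $\fP$ and $\fc$ have the same residue field. By condition (2) of the proposition, there is a product $g$ of nonnegative powers of the $g_i$ with
$$
\alpha_0g\equiv1\pmod\fc .
$$

\vskip1mm
\emph{Step 5: construction of $\alpha$ and $\xi$.} Choose $n$ so that $W_1^n$ and all $\beta_j^n$ lie in $Z'$. By Lemma \ref{L:dense}, the semigroup they generate contains an element $\beta$ for which $\xi'=\gamma\beta$ is as close as we wish to $\xi_v$ at all $v\in T_\infty$. Then $\xi'$ has the required approximation properties at all of $T$, and
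$$
\xi'\in Z',\qquad\xi'R=\fc\prod_j\fb_j^{s_j}\quad\text{for some }s_j\ge0 .
$$

Next choose $n'$ so that $W_1^{n'}$ and all $g_i^{n'}$ lie in $Z$ and are congruent to $1$ modulo $\fc$. In the same way, the semigroup they generate contains an element $g'$ for which $\alpha'=\alpha_0gg'$ has the required approximation properties at $T$. We have $\alpha'\in R$, and
$$
\alpha'\in Z,\qquad\alpha'\equiv1\pmod\fc,\qquad\alpha'R\text{ is a product of powers of }\fp_0,\dots,\fp_r .
$$

The ideals $\alpha'R$ and $\xi'R$ are now fixed, and it remains to adjust their generators. Since $m'$ is prime to $B$, we have $Z=Z^{m'}$. Hence $Z$ lies in the closure of $W^{mm'}$, whose elements are congruent to $1$ modulo $\fc$. So there is $w\in W$ with $\alpha'w\equiv1\pmod{\xi'R}$. Since $\xi'$ lies in the closure $Z'$ of $W$, there is also $w'\in W$ with $\xi'w'\equiv1\pmod{\alpha'R}$.

Each of these two conditions defines a coset of a subgroup of finite index in $W$. By Lemma \ref{L:units}(a), we may take $w$ and $w'$ arbitrarily close to $1$ in $D$. Then $\alpha=\alpha'w$ and $\xi=\xi'w'$ are as required.

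\vskip1mm
\emph{The function field case.} Since $|S|\ge2$, there is a nonconstant $S$-unit $u$. Passing to a power, we may assume that $u\in\Omega_v$ for $v\in T$. Pick $v_1\in S$ with $v_1(u)\ne0$, and put $M=\mu\,|v_1(u)|$. Multiplying $\xi_{v_1}$ by a $\mu$-th power, we may assume that $\mathbf y$ has nonzero degree. Then $\tau$ fixes a finite number $m$ of roots of unity of order dividing a power of $M$, and $\mu\mid m$.

By Lemma \ref{L:gen}, choose a prime $\fp_0=\alpha_0R$ with $\alpha_0\in\alpha_v\Omega_v$ for $v\in S\cup T$. Put $K=k(\zeta_m,\sqrt[m]{\alpha_0})$, and extend $\tau$ by Lemma \ref{L:Kummer}. Let $Z=1+\fp_0\cO_{\fp_0}$. Let $F$ be generated by $K$, $k_Z$ and the roots $\zeta_{m\ell}$ for the primes $\ell\mid M$ other than the characteristic.

The ramification index of $F/k$ at $v_1$ divides a power of $M$. So the valuation of $u$ at a place of $F$ above $v_1$ also divides a power of $M$, and Proposition \ref{P:ff} applies. Let $\fc\ne\fp_0$ be a prime of $R$ that it provides. By Lemma \ref{L:gen}, $\fc=\xi R$ with $\xi\in\xi_v\Omega_v$ for $v\in T$ and $\xi\equiv1\pmod{\fp_0}$.

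We have $\Nm\fc-1=mm'$ with $m'$ prime to $M$. Hence the index of $\langle u\rangle$ modulo $\fc$ divides $m$. Since $\fc$ splits completely in $K$, the element $\alpha_0$ is an $m$-th power modulo $\fc$. So $\alpha=\alpha_0u^j$ is congruent to $1$ modulo $\fc$ for some $j$, and the pair $\alpha,\xi$ is as required.
\end{proof}

\section{Proof of Theorem 1.1}

The necessity of the condition in (b) was noted after Lemma \ref{L:eps}. Let $(x_v)\in V(\mathbb A^S)$, and in case (b) assume that $\prod_{v\notin S}\eps_v(x_v)=1$. Let $T$ be a finite set of places, disjoint from $S$, such that $S\cup T$ contains the archimedean places and the places dividing $\mu$, and such that $A$ and $x_v$ are integral outside $S\cup T$. We are free to enlarge $T$. We must find a point of $V(R)$ close to $x_v$ for all $v\in T$, where $R$ is as in \S3.

By Lemmas \ref{L:geom} and \ref{L:eps}(a), we may assume that $Q_1Q_2Q_3$ does not vanish at $x_v$ for $v\in T$.

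\vskip1mm
\emph{The case $N=5$.} We enlarge $T$ at the outset so that $b\in R^\times$. For $v\in T$, let $(\alpha_v,\xi_v)$ be the coordinates (\ref{E:chart}) of $x_v$.

For $v\notin S\cup T$, the values $\alpha=\xi=1$ define a point of $V(\cO_v)$. So in case (b) we have $\eps_v(x_v)=1$ for these $v$, by Lemma \ref{L:eps}(b) and (d). It follows that $\prod_{v\in T}(\alpha_v,\xi_v)_v=1$.

Thus Theorem \ref{T:Key} applies in both cases and yields $\alpha,\xi\in R$. Its two congruences show that the elements $x_2,\dots,x_5$ defined by (\ref{E:chart}) lie in $R$. Then $x_1\in R$ as well, and this point is close to $x_v$ for $v\in T$.

\vskip1mm
\emph{The case $N\ge6$.} By strong approximation for the additive group, there is $z\in R^{N-5}$ close to the last $N-5$ coordinates of $x_v$ for all $v\in T$. Let $P$ be the product of the last $N-5$ factors of (\ref{E:main}) evaluated at $z$, and put $A'=AP^{-1}\in\SL_2(R)$.

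For $v\in T$, the matrix $A'$ is close to the product of the first five factors of $x_v$, whose upper right entry $Q_3(x_v)$ is nonzero. We may assume $T\ne\emptyset$, so the upper right entry of $A'$ is nonzero. Keeping the values of $\alpha$ and $\xi$ in (\ref{E:chart}), we obtain points $y_v\in V_5(A')(k_v)$ such that $(y_v,z)$ is close to $x_v$. For $v\notin S\cup T$, choose any $y_v\in V_5(A')(\cO_v)$, using (\ref{E:local}).

In case (b), Lemma \ref{L:eps}(a) and (b) give $\eps_v(y_v,z)=\eps_v(x_v)$ for all $v\notin S$. By (\ref{E:eps}), the ratio $\eps_v(y_v,z)/\eps_v(y_v)$ is a product of Hilbert symbols of elements of $k^\times$ that do not depend on $v$. Hence $\prod_{v\notin S}\eps_v(y_v)=1$.

By the case $N=5$, there is $y\in V_5(A')(R)$ close to $y_v$ for $v\in T$. The point $(y,z)$ is the one we need. \hfill$\square$

\begin{rem}
For the example in the introduction, take $k=\Q$ and $S=\{2,3\}$. The real point $\big(\frac{d-1}b,\frac b2,0,\frac b2,\frac{a-1}b\big)$ of $V_5(A)$ can be deformed, by (\ref{E:chart}), to one with all coordinates positive. Now apply Theorem \ref{T:Main}(a), using (\ref{E:local}) at the primes other than $2$ and $3$.
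\end{rem}

We turn to Corollary \ref{C:width}. Now $S$ contains the archimedean places, and $|S|\ge2$ because $\cO^\times$ is infinite. Call a word \emph{admissible at $v$} if its factors lie in $U(\cO_v)\cup L(\fq\cO_v)$. For each $N$, admissibility at all $v\notin S$ is an open condition on $V_N(A)(\mathbb A^S)$.

Suppose for the moment that $k$ is a number field. Put $\cO_v^{(0)}=\cO_v^\times$, and let $\cO_v^{(h)}$, $h\ge1$, be the usual higher unit groups. For $h=v(\fq)$, let $\Delta_v$ be the group generated by the symbols $(\cO_v^{(h)},\cO_v^\times)_v$. It is a $p$-group, where $p$ is the residue characteristic, and it is trivial if $v\nmid\mu$. For $v\mid\mu$ we use the following facts from \cite[(A.17)]{BMS}:
\begin{itemize}
\item $\Delta_v$ is also generated by the symbols $(\cO_v^{(h+1)},k_v^\times)_v$;
\item $\Delta_v$ is the whole $p$-primary part of $\mu(k)$ if $h=0$;
\item $\Delta_v$ is trivial if and only if $h\ge v(\mu)+v(p)/(p-1)$.
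\end{itemize}
So if $\cO$ is the ring of integers of $k$, then all $\Delta_v$ are trivial exactly when $\mu\prod_{p\mid\mu}(1-\zeta_p)$ divides $\fq$.

\begin{lem}\label{L:Delta}
Let $A\in\Gamma_1(\fq\cO_v)$. The values of $\eps_v$ on the admissible words with product $A$ form a single coset of $\Delta_v$. Each of them is attained on an admissible point of $V_6(A)$.
\end{lem}

\begin{proof}
We first show that an admissible word with product $1$ has $\eps_v\in\Delta_v$. For $v\nmid\mu$ this is Lemma \ref{L:eps}(b). For $h=0$ it follows in the same way from the splitting of the prime-to-$p$ part of $\widetilde G_v$.

Let $v\mid\mu$ and $h\ge1$. Consider an initial segment of the word, with product $P$ and first row $(a,b)$; note that $a\in\cO_v^{(h)}$. We follow the quantity $\eps_v\cdot(a,t(P))_v$ along the word. By (\ref{E:cocycle}), a factor $U(x)$ does not change it. A factor $L(x)$ leaves it unchanged if $b=0$, and otherwise multiplies it by $(1+bx/a,\,b)_v$. This symbol lies in $\Delta_v$: either $b$ is a unit, or $1+bx/a\in\cO_v^{(h+1)}$. The quantity starts at $1$ and ends at $\eps_v$, which proves the claim. It follows that all admissible words with product $A$ have their values in one coset of $\Delta_v$.

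Now choose $x_6\in\cO_v$ so that the upper right entry of $AU(-x_6)$ is a unit. For all $\alpha\in\cO_v^{(h)}$ and $\xi\in\cO_v^\times$, the formulas (\ref{E:chart}) give an admissible point of $V_5(AU(-x_6))$, and hence one of $V_6(A)$. On these points $\eps_v$ is a constant times $(\alpha,\xi)_v$. The values of a bimultiplicative pairing into a cyclic $p$-group fill the subgroup that they generate, so the whole coset occurs.
\end{proof}

\begin{proof}[Proof of the upper bounds in Corollary \ref{C:width}]
Let $A\in E(\fq)$. If $b=0$, then $a$ is a unit, and the operations $(a,0)\to(a,1)\to(1,1)\to(1,0)$ show that four factors suffice. So let $b\ne0$. By (\ref{E:local}), $V_5(A)$ has an admissible point at each $v\notin S$. If some place in $S$ is not complex, Theorem \ref{T:Main}(a) gives a factorization of length $5$.

Suppose that all places in $S$ are complex. Since $A\in E(\fq)$, it is the product of some word $x$ that is admissible everywhere, and $\prod_{v\notin S}\eps_v(x)=1$. By Lemma \ref{L:Delta}, at each $v\notin S$ there is an admissible point of $V_6(A)$ with invariant $\eps_v(x)$. Theorem \ref{T:Main}(b) gives a factorization of length $6$. If all $\Delta_v$ are trivial, then every admissible point of $V_5(A)$ has invariant $\eps_v(x)$, and we get length $5$.
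\end{proof}

\section{Examples}

We use the following standard fact. If $R$ is a ring of $S'$-integers of $k$ with $S'$ finite, then for infinitely many primes $\fm$ the image of $R^\times$ in $(R/\fm)^\times$ has index at least $3$. Indeed, take $\fm$ to split completely in $k(\zeta_\ell,\sqrt[\ell]{R^\times})$, for an odd prime $\ell$ different from the characteristic.

The first two propositions complete the proof of Corollary \ref{C:width}. For $\cO=\Z[1/p]$ with $p>7$ and $\fq=\cO$, the first is \cite[Proposition 5.1]{MRS}.

\begin{prop}\label{P:four}
The width of $E(\fq)$ is at least $5$.
\end{prop}

\begin{proof}
Choose a prime $\fm\nmid\fq$ as above for $R=\cO$. Call a class in $(\cO/\fm)^\times$ \emph{special} if it contains a unit, or if its inverse contains a generator of $\fq$. The special classes form at most two cosets of the image of $\cO^\times$, so some class is not special.

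Take $y\in\fq$ with $y\not\equiv0,-1\pmod\fm$. Choose $z\in\cO$ so that $b=1+z(1+y)$ is prime to $y$ and represents a nonspecial class. The matrix $U(1)L(y)U(z)\in E(\fq)$ has first row $(1+y,b)$. Its diagonal entries are mutually inverse modulo $b$, so both of them, decreased by $1$, are prime to $b$.

Multiplication by $L(\fq)$ on the right and on the left changes the two diagonal entries independently by arbitrary elements of $b\fq$. By Dirichlet's theorem for the ray classes modulo $b\fm$, we obtain $A\in E(\fq)$, with the same entry $b$, such that $a,d\in\fm$ and the ideals $(a-1)\fq^{-1}$ and $(d-1)\fq^{-1}$ are prime. Note that $bc\equiv-1\pmod\fm$.

Suppose that $A=L(x_1)U(x_2)L(x_3)U(x_4)$ with $x_2\in\cO$ and $x_3\in\fq$. Then $x_2x_3=a-1$, so either $x_2$ is a unit or $x_3$ generates $\fq$. Modulo $\fm$ we have $x_2\equiv b$ and $x_3\equiv-b^{-1}$. Hence $b$ is special, a contradiction.

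Suppose that $A=U(x_1)L(x_2)U(x_3)L(x_4)$ with $x_2\in\fq$ and $x_3\in\cO$. Then $x_2x_3=d-1$, and modulo $\fm$ we have $x_2\equiv c\equiv-b^{-1}$ and $x_3\equiv b$. This leads to the same contradiction.
\end{proof}

\begin{prop}\label{P:five}
If all places in $S$ are complex and $\Delta_{v_1}\ne1$ for some $v_1$, then the width of $E(\fq)$ is at least $6$.
\end{prop}

\begin{proof}
An alternating word of length five with product $1$ also has product $1$ in $\widetilde G_v$. Indeed, by symmetry we may assume that it is a point of $V_5(1)$. Then $x_2x_3=0$ and $x_2+x_4=0$, and the word collapses by the additivity of the lifts.

By Lemma \ref{L:Delta}, there is a word of length six, admissible at $v_1$, whose product in $\widetilde G_{v_1}$ is a nontrivial element $\zeta\in\mu(k)$. Choose words $x^{(n)}$ over $\cO$, admissible everywhere, that converge to this word at $v_1$ and to the zero word at the other places dividing $\mu$. Let $A_n\in E(\fq)$ be their products.

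Suppose that each $A_n$ is the product of a word $y^{(n)}$ of length five that is admissible everywhere. Passing to a subsequence, we may assume that the $y^{(n)}$ have the same pattern and converge at each $v\mid\mu$. The limits have product $1$, so the products of the $y^{(n)}$ in $\widetilde G_v$ tend to $1$.

Hence, for large $n$, the ratio $\eps_v(x^{(n)})/\eps_v(y^{(n)})$ equals $\zeta$ at $v_1$ and $1$ at the other places dividing $\mu$. It equals $1$ at all remaining places by Lemma \ref{L:eps}(a) and (b). This contradicts Lemma \ref{L:eps}(c).
\end{proof}

Finally, we show that the range of Theorem \ref{T:Main} cannot be enlarged.

\begin{prop}\label{P:sharp}
The conclusion of Theorem \ref{T:Main} fails in each of the following cases:

{\rm(i)} $S$ is any finite set, and either $N=4$ and $a\ne0,1$, or $N=5$, $b=0$ and $a\ne1$;

{\rm(ii)} $|S|\le1$, and $N$ and $A$ are as in Theorem \ref{T:Main}.
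\end{prop}

\begin{proof}
Start from a point of $V(k)$. Take a large finite set $T$, disjoint from $S$, such that this point and the isomorphism (\ref{E:iso}) are integral outside $S\cup T$. We shall replace the point, at finitely many places outside $S\cup T$, by other integral points. By Lemma \ref{L:eps}(b), this does not affect the reciprocity condition. It suffices to reach in this way an adelic point that is not a limit of rational points.

(i) By (\ref{E:iso}), $V$ is the hyperbola $x_2x_3=a-1$, or its product with a line. We may assume that $a-1\in R^\times$. Then $x_2\in R^\times$ at every point of $V(R)$. On $V(\cO_\fm)$, however, $x_2$ takes all values in $\cO_\fm^\times$. Now choose $\fm$ so that $R^\times$ does not map onto $(R/\fm)^\times$.

(ii) The hypersurface in (\ref{E:iso}) is $Y_n(\lambda)$ with $n\ge3$ and $\lambda\ne0$. Choose distinct places $v_2,\dots,v_{n+1}$ outside $S\cup T$. Setting $x_i=0$ turns $Q_n$ into a continuant of length $n-2\ge1$, which takes every integral value. So $V(\cO_{v_i})$ contains a point with $x_i=0$. By Lemma \ref{L:geom}, it also contains points at which $x_i$ is nonzero and arbitrarily small. Use such a point at $v_i$, for each $i$.

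For any given $\eta\in(0,1)$ we obtain an adelic point with the following property: each rational point near it satisfies $0<\prod_{v\notin S}|x_i|_v<\eta$ for $2\le i\le n+1$. By the product formula, such a rational point can exist only if $S=\{v\}$ and $|x_i|_v>1/\eta$ for all these $i$. But then, for small $\eta$, the monomial $x_2\cdots x_{n+1}$ dominates the other terms of $Q_n$ at $v$, and $|Q_n|_v>|\lambda|_v$. This is impossible on $Y_n(\lambda)$.
\end{proof}

\end{document}
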